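\documentclass[12pt]{amsart}

\usepackage{amssymb,amsthm,amsfonts,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\rk}{\operatorname{rk}}

\def \le {\leqslant}
\def \ge {\geqslant}


\title{Large finite groups of birational selfmaps of threefolds}
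\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a rationally connected threefold is rational if and only if it has arbitrarily large finite groups of birational selfmaps, and describe all threefolds that have such groups. We also linearize large finite subgroups of order coprime to $30$ in the space Cremona group, and construct a fourfold with a non-Jordan group of birational selfmaps whose connected algebraic subgroups are all linear.
\end{abstract}

\maketitle

\section{Introduction}

Two boundedness properties organize what is known about finite groups of birational selfmaps. A group $\Gamma$ has \emph{bounded finite subgroups} if their orders do not exceed some constant. It is \emph{Jordan} \cite[Definition~2.1]{Popov} if each of its finite subgroups has a normal abelian subgroup of index bounded in terms of~$\Gamma$. All varieties below are defined over $\CC$ unless another field is specified.

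The group $\Bir(X)$ is known to be Jordan when $X$ is rationally connected (see \cite{PS-RC} and \cite{Birkar}) and when $X$ is not uniruled (see \cite{PS-Bir}). It is not Jordan when $X$ is the product of an abelian variety and~$\PP^1$ (see \cite{Zarhin}). For the varieties in between, one studies the maximal rationally connected fibration and tries to show that finite groups acting on its base, or on its fiber, are bounded. This is how Yu.~Prokhorov and C.~Shramov classified threefolds with non-Jordan $\Bir(X)$ in \cite{PS-3folds}. The same dichotomy underlies their proof that automorphism groups of Moishezon threefolds are Jordan \cite{PS-Moishezon}, a result later extended to all dimensions in~\cite{MPZ}.

For rationally connected fibers of dimension one or two, boundedness is governed by rationality, see \cite[Corollary~4.11]{BZ} and \cite[Theorem~1.6]{PS-3folds}. Prokhorov and Shramov asked whether this persists in dimension three, and noted that the answer was unknown even for a smooth cubic threefold \cite[Question~4.8]{PS-3folds}; see also the discussion in~\cite{Golota}. J.~Xu proved that a rationally connected $n$-fold is rational if it carries a faithful action of $(\ZZ/p\ZZ)^n$ for a large prime~$p$, see \cite[Theorem~4.5]{Xu}. Our main result answers the question.

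\begin{theorem}\label{theorem:main}
Let $X$ be a rationally connected threefold. Then the group $\Bir(X)$ has bounded finite subgroups if and only if $X$ is not rational.
\end{theorem}

\begin{corollary}\label{corollary:Jordan}
Let $X$ be a variety of any dimension such that the geometric generic fiber of its maximal rationally connected fibration is a non-rational threefold. Then $\Bir(X)$ is Jordan. In particular, for a non-trivial abelian variety $A$ and a rationally connected threefold $Y$, the group $\Bir(A\times Y)$ is Jordan if and only if $Y$ is not rational.
\end{corollary}

For rational $X$ the method gives information on conjugacy. In the plane Cremona group, elements of a given odd order other than $3$, $5$, $9$, $15$ are all conjugate \cite{Blanc}. In dimension three, finite abelian groups have been studied up to abstract isomorphism, see \cite{Loginov} and the references there. We prove the following.

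\begin{theorem}\label{theorem:Cremona}
There is a constant $N$ such that every finite subgroup of $\Bir(\PP^3)$ whose order is greater than $N$ and coprime to $30$ is conjugate to a subgroup of the diagonal torus of $\PGL_4(\CC)$. For $n>N$, the elements of order $n$ in $\Bir(\PP^3)$ form a single conjugacy class if and only if $n$ is coprime to~$30$.
\end{theorem}

Theorem~\ref{theorem:main} leads to a description of all projective (equivalently, Moishezon) threefolds with large finite groups of birational selfmaps.

\begin{theorem}\label{theorem:all}
Let $X$ be a threefold. Then $\Bir(X)$ has unbounded finite subgroups if and only if $X$ is birational to one of the following:
\begin{itemize}
\item[(i)] a product of a surface and $\PP^1$;
\item[(ii)] a threefold with a faithful action of a non-trivial abelian variety;
\item[(iii)] a conic bundle over a smooth projective surface $B$ whose (possibly empty) ramification curve is invariant under a non-trivial abelian variety contained in $\Aut(B)$.
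\end{itemize}
\end{theorem}

In case~(iii) the finite groups need not come from any algebraic group. This has a consequence for Jordan property. Xu showed that non-Jordan groups $\Bir(X)$ in dimension three are accounted for by actions of semi-abelian varieties with non-trivial toric and abelian parts, and conjectured such a description in general, see \cite[Theorem~1.6 and Conjecture~1.7]{Xu}. It fails in dimension four.

\begin{theorem}\label{theorem:example}
There is a threefold $X$ such that $\Bir(X)$ has unbounded finite subgroups but no non-trivial connected algebraic subgroups. Furthermore, the group $\Bir(X\times\PP^1)$ is not Jordan, although all of its connected algebraic subgroups are linear.
\end{theorem}

The difficulty in Theorem~\ref{theorem:main} is that different finite groups act on different Mori fiber spaces, which need not form a bounded family. In the essential case the group rotates the base of a fibration into surfaces over~$\PP^1$. We attach to the generic fiber a finite birationally invariant subset of the base, and bound its size in terms of $X$ alone (Proposition~\ref{proposition:bound}). A rotation of large order then forces the fibration to be homogeneous. The bound combines the Sarkisov program with boundedness of Fano varieties, as was done for other purposes in \cite{CS} and~\cite{BLZ}. The use of the divisor $4K+\Delta$ on the base of a conic bundle goes back to~\cite{Sarkisov}.

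We do not compute the constants. We do not know whether a non-ruled rationally connected variety of higher dimension always has bounded finite groups of birational selfmaps.

\section{Some criteria for torus actions}

Here we gather several ways to produce a torus from a finite group. By a torus in $\Bir(X)$ we mean a faithful rational action of a torus of positive dimension. By Rosenlicht's theorem, a variety with a faithful rational action of $\Gm$ is equivariantly birational to $\Gm\times Y$. Thus a rationally connected threefold with a torus in $\Bir(X)$ is rational.

\begin{lemma}\label{lemma:degree}
For every $e$ there is a constant $c$ with the following property. Let $V\subset\PP^r$ be a variety of dimension at most $3$, and let $D\subset V$ be a reduced, possibly empty, divisor. Assume that $r$, $\deg V$ and $\deg D$ are at most~$e$. Let $G\subset\PGL_{r+1}(\CC)$ be a finite group of order greater than $c$ that preserves $V$ and $D$ and acts faithfully on~$V$. Then $G$ normalizes a non-trivial torus $T\subset\Aut(V)$ preserving~$D$. If $|G|$ is coprime to $6$, then $G$ centralizes~$T$.
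\end{lemma}

\begin{proof}
By Jordan's theorem, the preimage of $G$ in $\SL_{r+1}(\CC)$ has a normal abelian subgroup $A$ of bounded index. Let $T_A$ be the group of invertible operators that are scalar on each isotypic component of~$A$. In suitable coordinates it is one of finitely many subtori of the diagonal torus. The subgroup $T'\subset T_A$ preserving $V$ and $D$ consists of the elements that rescale their Chow forms. So it is cut out by characters taken from a finite set depending only on~$e$, and has a bounded number of connected components. It contains $A$ and is normalized by~$G$. Hence for large $|G|$ the image $T$ of its identity component in $\Aut(V)$ is non-trivial. The last assertion holds because $\dim T\le 3$, and the order of a finite subgroup of $\GL_3(\ZZ)$ has no prime factors other than $2$ and~$3$.
\end{proof}

In the next two lemmas $k$ is the function field of a variety, possibly a point. A finite group $G$ acts faithfully on a $k$-variety $S$ over some action on~$k$, and $G_0\subset G$ is the subgroup acting trivially on~$k$.

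\begin{lemma}\label{lemma:fiberwise}
Let $S_{\bar k}$ be $\PP^1$, $\PP^2$, $\PP^1\times\PP^1$, or the del Pezzo surface of degree~$6$. Suppose that $|G|$ is coprime to $6$ and $G_0\ne 1$. Then $G$ centralizes a torus in $\Bir(X)$, where $\CC(X)=k(S)$.
\end{lemma}

\begin{proof}
The group $G_0$ lies in the identity component of $\Aut(S)$, which is a form of $\PGL_2$, $\PGL_3$, $\PGL_2\times\PGL_2$ or~$\Gm^2$. Over $\bar k$ it lies in a maximal torus, since its order is coprime to~$6$. Its connected centralizer is a Levi subgroup, whose center is a $k$-torus containing $G_0$ and normalized by~$G$. Let $M$ be the cocharacter lattice of this torus, and let $\ell\ge 5$ be a prime dividing~$|G_0|$. As $k$ contains all roots of unity, the Galois group has non-zero invariants in $M/\ell M$. It acts on $M$ through a group of order coprime to~$\ell$, so it has non-zero invariants in~$M$. Thus the maximal split subtorus has the form $T\otimes k$ for a non-trivial complex torus~$T$. The group $G$ acts trivially on its cocharacter lattice, and therefore centralizes $T\subset\Bir(X)$.
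\end{proof}

\begin{lemma}\label{lemma:lattice}
Let $S$ be a del Pezzo surface of degree at most~$4$. If $|G|$ is coprime to $30$ and $\rk\Pic(S)^G=1$, then $\rk\Pic(S)=1$.
\end{lemma}

\begin{proof}
Let $W$ be the Weyl group of the root lattice $K_S^\perp\subset\Pic(S_{\bar k})$. Let $\Gamma\subset W$ be the image of the Galois group, and let $\Gamma'\subset W$ be generated by $\Gamma$ and the lifts of the elements of~$G$. Then $\Gamma'/\Gamma$ is a quotient of~$G$. Suppose that $L=(K_S^\perp\otimes\QQ)^\Gamma$ is non-zero. Then $\Gamma'\ne\Gamma$. Looking at the order of $W$, we see that $[\Gamma':\Gamma]=7$, the lattice is $\mathrm E_7$ or~$\mathrm E_8$, and $\Gamma'/\Gamma$ is generated by an element $\sigma\in\Gamma'$ of order~$7$.

By Sylow's theorem $\sigma$ lies in the Weyl group of a sublattice~$\mathrm A_6$. Since $\sigma$ has no invariants in $L$, the space $L$ is spanned by this sublattice. The pointwise stabilizer of $L$ in $W$ is generated by reflections and contains~$\Gamma$. So the roots orthogonal to $L$ span~$L^\perp$. Thus $\mathrm A_6\oplus\mathrm A_1$ has finite index in $\mathrm E_7$, or one of $\mathrm A_6\oplus\mathrm A_2$ and $\mathrm A_6\oplus 2\mathrm A_1$ has finite index in~$\mathrm E_8$. The square of the index would be $7$, $21$ or $28$, which is absurd.
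\end{proof}

A conic bundle over a surface $B$ is determined, up to birational equivalence over~$B$, by the class $\alpha\in\Br(\CC(B))$ of its generic fiber. On every normal model $B'$ of $\CC(B)$ this class has a reduced \emph{ramification curve} $\Delta_{B'}$. The residues of $\alpha$ give a non-trivial double cover of each of its components. We will use the reciprocity law \cite{AM}: at a smooth point of $B'$, these covers are branched on an even number of the branches of~$\Delta_{B'}$.

\begin{lemma}\label{lemma:conic}
Let $X$ be a conic bundle over a rational surface~$B$. Suppose that a non-trivial torus $T$ acts faithfully on a dense open subset $U\subset B$ where $\alpha$ is unramified. Then $X$ is rational. Suppose also that a finite group $G\subset\Bir(X)$ of odd order preserves the conic bundle, acts faithfully on $B$, and centralizes~$T$. Then $G$ centralizes a torus in~$\Bir(X)$.
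\end{lemma}

\begin{proof}
We may assume that $T=\Gm$ and $U=\Gm\times C$ for a rational curve~$C$. Let $u$ be the coordinate on~$\Gm$. Since $\Br(\CC(C))=0$, Faddeev's exact sequence shows that $\alpha$ is determined by its residue at $u=0$, represented by some $\delta\in\CC(C)^*$. Hence $X$ is birational to the variety
$$
a^2-\delta b^2=u,
$$
which is rational. The action $(a,b,u)\mapsto(ta,tb,t^2u)$ of $t\in\Gm$ covers the action of $t^2$ on~$U$.

For the second assertion, shrink the original set $U$ so that $G$ acts on it freely. The conic bundle $X/G$ is unramified over $U/G$, because $|G|$ is odd. By the above, $T$ acts rationally on $X/G$ so that $t$ covers the action of $t^2$ on~$U/G$. This gives a non-trivial action of $T$ on $(X/G)\times_{U/G}U$ commuting with~$G$, and the latter variety is $G$-birational to~$X$.
\end{proof}

\begin{lemma}\label{lemma:linear}
Let $G\subset\Bir(\PP^n)$ be a finite group of order coprime to~$30$. Suppose that either $n\le 2$, or $n=3$ and $G$ centralizes a torus. Then $G$ is conjugate to a subgroup of the diagonal torus.
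\end{lemma}

\begin{proof}
The case $n=1$ is clear. Let us show that for $n=2$ a non-trivial group $G$ centralizes a torus. Take a $G$-Mori fiber space $S$ birational to~$\PP^2$. If $S$ is a del Pezzo surface with $\rk\Pic(S)^G=1$, then $K_S^2\ge 5$ by Lemma~\ref{lemma:lattice}. Also $K_S^2\neq 5$, since the automorphism group has order $120$ in that case. So Lemma~\ref{lemma:fiberwise} applies. If $S$ is a conic bundle, then either Lemma~\ref{lemma:fiberwise} applies to the generic fiber, or $G$ acts faithfully on the base. In the latter case the generic fiber descends to a conic over $\CC(\PP^1)^G$, which has a point. Then $S$ is $G$-birational to $\PP^1\times\PP^1$ with the trivial action on one factor.

Now let $n$ be $2$ or $3$, and let $G$ centralize~$\Gm$. Write $\CC(\PP^n)=\CC(Y)(u)$, where $\CC(Y)$ is the field of invariants of $\Gm$ and $u$ has weight~$1$. The kernel $G_0$ of the action of $G$ on $Y$ acts on the line $M=\CC(Y)u$ by a character. By induction we may assume that $Y=\PP^{n-1}$ with a diagonal action of $G/G_0$. The reflexive hull of the subsheaf of $M$ generated by the orbit of $u$ is a $G$-linearized line bundle on~$Y$. Its fiber at a fixed point gives a character $\chi$ of $G$ extending that of~$G_0$. Applying Hilbert's Theorem~90 to the action of $G/G_0$ on $M\otimes\chi^{-1}$, we find a non-zero $u'\in M$ on which $G$ acts by~$\chi$. Together with the coordinates on $Y$ it diagonalizes~$G$.
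\end{proof}

\section{Some invariants of surfaces}

Throughout this section $k=\CC(Z)$ for a smooth projective curve~$Z$. A \emph{Mori surface} over $k$ is a del Pezzo surface of Picard rank~$1$, or a conic bundle over $\PP^1_k$ of Picard rank~$2$. In the second case the degenerate fibers lie over the ramification locus $D\subset\PP^1_k$ of the Brauer class, their components form the residue double cover of~$D$, and $K_S^2=8-\deg D$. Smooth projective geometrically rational surfaces over $k$ have $k$-points \cite{GHS}, so the classification of V.~Iskovskikh takes the following form.

\begin{theorem}[{\cite[Theorems~2.5 and~2.6]{Iskovskikh}, see also \cite[Theorem~2.1]{PS-3folds}}]\label{theorem:Iskovskikh}
A del Pezzo surface or a conic bundle over $\PP^1_k$ with $K^2\ge5$ is $k$-rational. A Mori surface with $K^2\le 4$ is not, and every Mori surface birational to it is obtained from it by a sequence of the following operations:
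\begin{itemize}
\item[(a)] passing to an isomorphic Mori surface;
\item[(b)] a birational map of conic bundles over the same base;
\item[(c)] blowing up a $k$-point outside the lines on a del Pezzo surface of degree $4$, which gives a conic bundle with $K^2=3$, or the inverse of this;
\item[(d)] switching between two conic bundles on a del Pezzo surface of degree $4$ whose fiber classes add up to $-K$.
\end{itemize}
\end{theorem}

\begin{definition*}
Let $S$ be a Mori surface with $K_S^2\le 4$. Let $k_S$ be the splitting field of the Galois module $\Pic(S_{\bar k})$. If $S$ is a conic bundle, let $\Lambda(S)\subset k_S$ be the set of cross-ratios of all ordered quadruples of distinct degenerate geometric fibers. If $S$ has Picard rank~$1$, let $\Lambda(S)\subset k_S$ be the union of these sets over all conic bundle structures on~$S_{\bar k}$. Denote by $\Sigma(S)\subset Z$ the finite set of points over which $k_S$ is ramified or some element of $\Lambda(S)$ has a zero or a pole.
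\end{definition*}

\begin{lemma}\label{lemma:invariance}
The set $\Sigma(S)$ and the validity of the inequality $K_S^2\ge 1$ depend only on the birational class of $S$ over~$k$.
\end{lemma}

\begin{proof}
The operations of Theorem~\ref{theorem:Iskovskikh} preserve the inequality and the field~$k_S$. For (b) this holds because the Galois action on the Picard group is determined by the double cover of~$D$. Operations (a) and (b) also preserve~$\Lambda(S)$.

Over $\bar k$, a del Pezzo surface of degree $4$ is the blow up of five points $p_1,\dots,p_5$ on a smooth conic $Q\subset\PP^2$. Its ten conic bundles form five pairs as in~(d), and the members of each pair are interchanged by an automorphism, see \cite[\S8.6]{Dolgachev}. One member of the $i$-th pair is the projection from~$p_i$, whose degenerate fibers correspond to the other four points on~$Q$. So (d) preserves~$\Lambda(S)$.

After blowing up a sixth point $p$ as in (c), the conic bundle is given by the cubics through $p_1,\dots,p_5$ that are singular at~$p$. The lines $pp_i$ are components of its five degenerate fibers. The curve $Q$ is a section, and it meets these fibers at the images of the points $p_i$ under the involution of $Q$ defined by~$p$. So (c) preserves $\Lambda(S)$ as well.
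\end{proof}

\begin{remark}
For a finer study of the birational models of del Pezzo surfaces of degree $4$, see~\cite{ST}.
\end{remark}

\begin{lemma}\label{lemma:homogeneous}
Let $Z^\circ$ be either $\Gm\subset Z=\PP^1$, or an elliptic curve~$Z$. Let $S$ be a Mori surface with $K_S^2\le4$ and $\Sigma(S)\cap Z^\circ=\varnothing$. Put $P=S$ if $S$ has Picard rank $1$, and $P=(\PP^1_k,D)$ otherwise. Then $P$ is the generic fiber of
$$
(\tilde Z\times P_0)/\Gamma\to Z^\circ,
$$
where $P_0$ is defined over $\CC$, and $\tilde Z\to Z^\circ$ is an isogeny whose kernel $\Gamma$ acts on~$P_0$. The resulting action of $\tilde Z$ commutes with all automorphisms of $P$ that cover translations of~$Z^\circ$. If $S$ is a conic bundle, then this action preserves the ramification curve on $(\tilde Z\times\PP^1)/\Gamma$.
\end{lemma}

\begin{proof}
The field $k_S$ is unramified over $Z^\circ$, so $k_S=\CC(\tilde Z)$ for an isogeny $\tilde Z\to Z^\circ$. For $\lambda\in\Lambda(S)$ both $\lambda$ and $1-\lambda$ are invertible regular functions on~$\tilde Z$. Hence $\lambda$ is constant.

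It follows that $P\otimes k_S\cong P_0\otimes k_S$ for some $P_0$ over~$\CC$. This is clear for $(\PP^1_k,D)$. A del Pezzo surface becomes over $k_S$ the blow up of points $p_1,p_2,\ldots$ of $\PP^2$, and we may take $p_1,\dots,p_4$ to be the standard frame. Each further point is then determined by two elements of $\Lambda(S)$, coming from the projections from $p_1$ and~$p_2$.

The group $\Aut(P_0)$ is finite, so the Galois group $\Gamma$ acts on $\tilde Z\times P_0$ diagonally. Furthermore, $P$ has no non-zero vector fields over~$k$. Thus an invariant vector field on $Z^\circ$ has only one lift to~$P$, namely the one given by the action of~$\tilde Z$. This implies the commutation.

If $S$ is a conic bundle, then the horizontal part of the ramification curve is $\tilde Z$-invariant and \'etale over~$Z^\circ$. Its double cover is \'etale, being split by~$k_S$. By reciprocity the residue along a fiber is an unramified cover of~$\PP^1$, so there is no vertical part.
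\end{proof}

\section{Some bounds for fibrations}

We now estimate $|\Sigma(S)|$ for the generic fibers of maps from a fixed threefold to~$\PP^1$. Call a rational function $x$ on a threefold \emph{admissible} if its generic fiber is birational over $k=\CC(x)$ to a Mori surface $S$ with $1\le K_S^2\le 4$. In this case put $\Sigma(x)=\Sigma(S)$.

\begin{lemma}\label{lemma:family}
Let $x$ be an admissible function on a threefold $Y\subset\PP^e$. Suppose that $Y$ and a general fiber of $x$ have degree at most~$e$. Then $|\Sigma(x)|$ is bounded in terms of~$e$.
\end{lemma}

\begin{proof}
The graphs of such functions have bounded degree in $\PP^e\times\PP^1$. Let $H$ be an irreducible subvariety of the Chow variety in which these graphs are dense. By Noetherian induction it suffices to find a bound on a dense open subset of~$H$.

Let $\Omega$ be the algebraic closure of~$\CC(H)$. The generic graph gives a surface over $\Omega(x)$. It is geometrically rational, because this property is constant in smooth families of projective surfaces. Choose a Mori surface $S$ birational to it. One has $K_S^2\le4$, since otherwise its general specializations would be rational over~$\CC(x)$. The surface~$S$, the birational map, the Galois cover of $\PP^1_\Omega$ splitting its Picard group, the components of the relevant degenerate fibers, and their cross-ratios all spread out over a variety \'etale over~$H$. After shrinking this variety, the Galois cover stays irreducible at all closed points, and its number of branch points and the degrees of the cross-ratios are constant. Thus the specializations of $S$ are Mori surfaces, and their sets $\Sigma$ have bounded size.
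\end{proof}

\begin{lemma}\label{lemma:conic-bound}
Let $X$ be a conic bundle over a normal projective surface~$B$, and let $x\in\CC(B)$ be an admissible function on~$X$. Let $C$ be a general member of a base point free linear system on~$B$. Suppose that $C$ is irreducible and $x|_C$ is not constant. Then
$$
|\Sigma(x)|\le 84+42\max\left\{0,\ \left(K_B+\tfrac12\Delta_B\right)\cdot C\right\}.
$$
\end{lemma}

\begin{proof}
The map $x\colon B\dashrightarrow\PP^1$ is birational to a $\PP^1$-bundle $\FF\to\PP^1$. Let $F$ be its fiber, and let $D$ be the horizontal part of~$\Delta_\FF$. By Lemma~\ref{lemma:invariance}, the number $d=D\cdot F$ satisfies $4\le d\le 7$. Choose $\FF$ so that the arithmetic genus of $D$ is minimal. An elementary transformation at a point of multiplicity $m$ on $D$ changes this genus by $\binom{d-m}{2}-\binom{m}{2}$. So all multiplicities of $D$ are at most~$d/2$.

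Write $K_\FF+\frac2dD\equiv\mu F$. The number of fibers over which $D$ is not \'etale is at most
$$
D\cdot(K_\FF+D+2F)=d(d-1)(\mu+2);
$$
in particular, $\mu+2\ge0$. Among the other fibers, let $F_1,\dots,F_r$ be those contained in~$\Delta_\FF$. Over each remaining point of $\PP^1$ the curve $D$ is \'etale, and so is its double cover by reciprocity. Such a point is not in~$\Sigma(x)$. Therefore,
$$
|\Sigma(x)|\le 42(\mu+2)+r\le 84+42\left(\mu+\tfrac r2\right).
$$

The divisor $\frac2dD+\frac12\sum F_i$ has multiplicity at most $1$ at every point, so it defines a canonical pair on $\FF$, see \cite[Theorem~4.5]{KM}. Its coefficients are at most~$\frac12$. Hence on a common resolution $W$ of $B$ and $\FF$ we have
$$
K_W+\tfrac12\Delta_W\equiv\left(\mu+\tfrac r2\right)F+E
$$
with $E$ effective. The curve $C$ moves, avoids the points over which $W\to B$ is not an isomorphism, and satisfies $F\cdot C\ge1$. Intersecting with $C$ completes the proof.
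\end{proof}

Mori fiber spaces are assumed to be terminal and $\QQ$-factorial. We use the Sarkisov program of \cite{Corti} and \cite{HM} in the following form.

\begin{theorem}[{\cite[\S3 and Theorem~4.28]{BLZ}}]\label{theorem:Sarkisov}
Every birational map between Mori fiber spaces is a composition of isomorphisms of Mori fiber spaces and links. For a link $V/B\dashrightarrow V'/B'$ there are contractions $B\to T\leftarrow B'$ compatible with it. If $\dim T<\dim B$, then $\rho(V/T)=2$, and $V$ is isomorphic in codimension $1$ over $T$ to a terminal variety $V^+$ such that $-K_{V^+}$ is nef and big over~$T$.
\end{theorem}

In the terminology of \cite{BLZ}, in the last case $V/T$ is a rank~$2$ fibration, and $V^+$ is the result of the $(-K_V)$-minimal model program over~$T$.

\begin{lemma}\label{lemma:link}
In the notation of Theorem~\ref{theorem:Sarkisov}, let $V$ be a rationally connected threefold, and let $\dim T<\dim B=2$. Then $B$ has a base point free linear system whose general member $C$ is irreducible and satisfies
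$$
\Delta_B\cdot C<-4K_B\cdot C\le 72.
$$
The curve $C$ is ample if $T$ is a point, and is a fiber of $B\to T$ otherwise.
\end{lemma}

\begin{proof}
The surface $B$ is rational, and has Du Val singularities by \cite[Theorem~1.2.7]{MP}. If $T$ is a point, then $\rho(B)=1$, so $B$ is a del Pezzo surface, and we take a general $C\in|-2K_B|$. Otherwise take a general fiber of $B\to T\cong\PP^1$. In both cases $-K_B\cdot C\le18$.

The preimage $R\subset V$ of $C$ is a smooth conic bundle over $C$ with $\delta\ge\Delta_B\cdot C$ degenerate fibers. By adjunction,
$$
K_V^2\cdot R-4C^2=K_R^2=8(1-g(C))-\delta=-4K_B\cdot C-4C^2-\delta.
$$
It remains to see that $K_V^2\cdot R>0$. If $T$ is a curve, then $-K_R$ is nef and big. If $T$ is a point, then some linear system $|-mK_V|$ has no fixed components and defines a birational map, and the same holds for its restriction to the general surface~$R$.
\end{proof}

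\begin{proposition}\label{proposition:bound}
Let $X$ be a rationally connected threefold. Fix a birational map from $X$ to a Mori fiber space $V_0/B_0$.
\begin{itemize}
\item[(i)] The numbers $|\Sigma(x)|$, for all admissible functions $x$ on $X$, are bounded.
\item[(ii)] Let $\CC(B)\subset\CC(X)$ define a conic bundle structure such that $4K+\Delta$ is pseudo-effective on every smooth projective model of~$\CC(B)$. Then $\CC(B)=\CC(B_0)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $x$ be admissible. The minimal model program over $\PP^1$ gives a Mori fiber space birational to $X$ such that $x$ is a function on its base. Connect it to $V_0/B_0$ by links.

Suppose that $x\in\CC(B_0)$. If $B_0$ is a curve, then $\CC(x)=\CC(B_0)$, and $|\Sigma(x)|$ is a fixed number. If $B_0$ is a surface, apply Lemma~\ref{lemma:conic-bound} to a fixed very ample linear system.

Otherwise the chain contains a link $V/B\dashrightarrow V'/B'$ with $x\in\CC(B)$ and $x\notin\CC(B')$. Then $x\notin\CC(T)$, so $\dim T<\dim B$. If $B$ is a surface, then $x$ is not constant on the curve $C$ of Lemma~\ref{lemma:link}, and Lemma~\ref{lemma:conic-bound} gives $|\Sigma(x)|\le 840$.

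If $B$ is a curve, then $T$ is a point, and the anticanonical model $Y$ of $V^+$ is a Fano threefold with canonical singularities. These are bounded by \cite{KMMT} or~\cite{Birkar}. Thus for some absolute constant $m$ the linear system $|-mK_V|$ maps $V$ birationally onto~$Y$, embedded with bounded degree into a space of bounded dimension. A general fiber of $V\to B$ is a del Pezzo surface of degree at most~$4$, and its image in $Y$ has degree at most~$4m^2$. Now (i) follows from Lemma~\ref{lemma:family}.

For (ii), start with a Mori fiber space whose base has function field~$\CC(B)$. A link with $\dim T=2$ does not change this field. The first link with $\dim T<2$ would give a moving curve $C$ with $(4K+\Delta)\cdot C<0$ by Lemma~\ref{lemma:link}. So there are no such links.
\end{proof}

\begin{lemma}\label{lemma:rotation}
For a rationally connected threefold $X$ there is a constant $n(X)$ with the following property. Let $x$ be an admissible function, and let a finite group $G\subset\Bir(X)$ preserve~$\CC(x)$. Suppose that the image of $G$ in $\Aut(\PP^1)$ has order greater than~$n(X)$. Then $X$ is rational. Moreover, in a suitable coordinate $\Sigma(x)\subset\{0,\infty\}$, and if $|G|$ is odd, then $G$ acts on $\Gm\subset\PP^1$ by translations.
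\end{lemma}

\begin{proof}
A finite subgroup of $\PGL_2(\CC)$ of order $n>60$ is cyclic or dihedral. In a standard coordinate its orbits in $\Gm$ have at least $n/2$ points. The set $\Sigma(x)$ is $G$-invariant by Lemma~\ref{lemma:invariance}, and has bounded size by Proposition~\ref{proposition:bound}. So it misses $\Gm$ if $n$ is large. By Lemma~\ref{lemma:homogeneous}, either there is a torus in $\Bir(X)$, or Lemma~\ref{lemma:conic} applies. In both cases $X$ is rational.
\end{proof}

\section{Proof of Theorems~\ref{theorem:main} and~\ref{theorem:Cremona}}

Both proofs start with the same reduction. Let $X$ be a rationally connected threefold, and let $G\subset\Bir(X)$ be a finite group. By the equivariant minimal model program (see \cite{Prokhorov}), $G$ acts on a $G$-Mori fiber space $V\to B$ birational to~$X$. Let $G_0$ be the kernel of the action on~$B$, and put $\bar G=G/G_0$. If $B$ is a point, then $V$ is a terminal Fano threefold. By their boundedness, Lemma~\ref{lemma:degree} applies to a pluri-anticanonical embedding of $V$ with an absolute constant~$e$. If $B$ is a surface, we replace it by the following model.

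\begin{lemma}\label{lemma:base}
If $\dim B=2$, then $\CC(B)$ has a smooth projective $\bar G$-model $B$ of one of the following types:
\begin{itemize}
\item[(A)] $4K_B+\Delta_B$ is nef;
\item[(B)] both $-K_B$ and $-(4K_B+\Delta_B)$ are ample;
\item[(C)] there is an equivariant conic bundle $x\colon B\to\PP^1$ whose fiber $F$ satisfies $d=\Delta_B\cdot F\le7$.
\end{itemize}
In case \textup{(A)} the threefold $X$ is not rational, and the pair $(B,\Delta_B)$ depends only on~$X$.
\end{lemma}

\begin{proof}
On any smooth model, a component $E$ of $\Delta$ satisfies
$$
(K+\Delta)\cdot E=2p_a(E)-2+(\Delta-E)\cdot E\ge0.
$$
Indeed, if $p_a(E)=0$, then the double cover of $E$ has at least two branch points, and other components pass through them by reciprocity. So every irreducible curve that is negative for $4K+\Delta$ is negative for~$K$. Take a smooth $\bar G$-model $B_1$ on which $\Delta$ has simple normal crossings, and run the $\bar G$-equivariant minimal model program for $K+\frac14\Delta$. All of its steps are $K$-negative, so it ends with a smooth surface of one of the three types.

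In case (A), let $W$ be a smooth model dominating $B_1$, and let $q\colon W\to B$ be the induced morphism. The pair $(B_1,\frac14\Delta_{B_1})$ is terminal, so
$$
K_W+\tfrac14\Delta_W=q^*\left(K_B+\tfrac14\Delta_B\right)+E,
$$
where $E$ is effective and its support is the whole exceptional locus of~$q$. Hence $4K+\Delta$ is pseudo-effective on all models. By Proposition~\ref{proposition:bound}(ii) the subfield $\CC(B)\subset\CC(X)$ is independent of~$G$, and $X$ is not birational to~$\PP^3$. The displayed formula is a Zariski decomposition, and $q$ contracts precisely its negative part. Thus $B$ is independent of $G$ as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
If $X$ is rational, then $\Bir(X)$ contains all finite cyclic groups. Suppose that $X$ is not rational, and let us bound~$|G|$.

If $B$ is a point, the bound follows from Lemma~\ref{lemma:degree}, because $\Bir(X)$ contains no tori.

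Let $B=\PP^1$, with coordinate~$x$. The generic fiber of $V\to B$ is a del Pezzo surface that is not rational over~$\CC(x)$. So its degree is at most~$4$, and $x$ is admissible. The group $G_0$ embeds into the Weyl group of~$\mathrm E_8$, and $|\bar G|\le n(X)$ by Lemma~\ref{lemma:rotation}.

Let $B$ be a surface. The generic fiber is a conic without points, so $|G_0|\le4$ by \cite[Corollary~4.11]{BZ}. By Lemma~\ref{lemma:conic} no non-trivial torus in $\Aut(B)$ preserves~$\Delta_B$. In case~(A), Minkowski's theorem gives a subgroup of bounded index in $\bar G$ acting trivially on $\Pic(B)$. It acts by projective transformations on a fixed embedding of~$B$, so its order is bounded by Lemma~\ref{lemma:degree}. In case~(B), apply the same lemma to the embedding given by $|-3K_B|$. In case~(C) we have $d\ge4$, since otherwise $X$ is rational by Theorem~\ref{theorem:Iskovskikh}. So $x$ is admissible. The kernel of the action of $\bar G$ on $\PP^1$ has order at most $d!$, and the image has order at most $n(X)$ by Lemma~\ref{lemma:rotation}.
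\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:Jordan}]
Let $Z$ be the base of the maximal rationally connected fibration. The algebraic closure of $\CC(Z)$ is isomorphic to~$\CC$. Hence the kernel of $\Bir(X)\to\Bir(Z)$ has bounded finite subgroups by Theorem~\ref{theorem:main}. Since $Z$ is not uniruled \cite{GHS}, the group $\Bir(Z)$ is Jordan and its finite abelian subgroups have bounded rank. Such an extension is Jordan; see \cite[Theorem~1.4, Lemma~4.2 and Proposition~4.3]{PS-3folds} for these facts. On the other hand, $\Bir(A\times\PP^3)$ is not Jordan by~\cite{Zarhin}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:Cremona}]
Let $X=\PP^3$, and let $|G|$ be large and coprime to~$30$. By Lemma~\ref{lemma:linear} it is enough to find a torus centralized by~$G$. If $B$ is a point, it is given by Lemma~\ref{lemma:degree}.

Let $B=\PP^1$. The generic fiber $S$ is a del Pezzo surface over $k=\CC(x)$ with $\rk\Pic(S)^G=1$. Suppose that $K_S^2\le4$. Then $S$ is a Mori surface by Lemma~\ref{lemma:lattice}, and $G_0$ is bounded. So $\bar G$ is large, and Lemmas~\ref{lemma:rotation} and~\ref{lemma:homogeneous} give the torus. Suppose that $K_S^2\ge5$. If $G_0\ne1$, then $K_S^2\neq5$, and Lemma~\ref{lemma:fiberwise} applies. If $G_0=1$, then $S$ descends to a del Pezzo surface over~$k^G$, which is rational by Theorem~\ref{theorem:Iskovskikh}. Then $X$ is $G$-birational to $\PP^1\times\PP^2$ with the trivial action on~$\PP^2$.

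Let $B$ be a surface. By Lemma~\ref{lemma:fiberwise} we may assume that $G_0=1$. Case~(A) does not occur, and case~(B) is settled by Lemmas~\ref{lemma:degree} and~\ref{lemma:conic}. In case~(C), put $k=\CC(x)$, let $G_1$ be the kernel of the action of $G$ on~$k$, and let $D\subset\PP^1_k$ be the generic fiber of~$\Delta_B$. There are three possibilities.

If $d\ge 4$, then $x$ is admissible and $|G_1|\le 7!$. The torus is given by Lemmas~\ref{lemma:rotation}, \ref{lemma:homogeneous} and~\ref{lemma:conic}.

If $d\le3$ and $G_1\neq1$, then $G_1$ fixes $D$ pointwise. As in Lemma~\ref{lemma:fiberwise}, the group $G_1$ lies in a split one-dimensional torus of $\Aut(\PP^1_k)$, which gives a torus in $\Bir(B)$ centralized by~$G$. This torus fixes $D$ and preserves the fibers of~$x$, so Lemma~\ref{lemma:conic} applies.

If $d\le3$ and $G_1=1$, then the generic fiber of $X/G$ over $k^G$ is birational to a conic bundle with $d$ degenerate fibers, because $|G|$ is odd. It is rational over~$k^G$, and again $X$ is $G$-birational to $\PP^1\times\PP^2$ with the trivial action on~$\PP^2$. This proves the first assertion.

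Diagonal elements of order $n$ correspond to vectors of order $n$ in $(\ZZ/n\ZZ)^3$. The group $\GL_3(\ZZ)$ of monomial transformations is transitive on them. So for $n>N$ coprime to $30$ there is one conjugacy class.

Finally, let $n$ be divisible by $\ell\in\{2,3,5\}$. There is a del Pezzo surface $S$ with an automorphism $\sigma$ of order $\ell$ that fixes a curve of positive genus pointwise (see \cite{Blanc}). By \cite{BP} one has $H^1(\langle\sigma\rangle,\Pic(S))\neq0$. Let $g$ act on $S\times\PP^1$ by $\sigma$ and by a rotation of order~$n$. Then
$$
H^1\big(\langle g\rangle,\Pic(S\times\PP^1)\big)\cong H^1\big(\langle\sigma\rangle,\Pic(S)\big)\ne0.
$$
This group is an equivariant birational invariant that vanishes for linear actions. Hence $g$ is not conjugate to a diagonal element of order~$n$.
\end{proof}

\section{Proof of Theorems~\ref{theorem:all} and~\ref{theorem:example}}

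The large groups in case (iii) of Theorem~\ref{theorem:all} come from the period-index theorem of A.~J.~de Jong \cite{deJong}. It implies that every class of order $2$ in the Brauer group of the function field of a surface is the class of a conic.

\begin{lemma}\label{lemma:lift}
Let $X$ be a conic bundle over a smooth projective surface~$B$, and let $A\subset\Aut(B)$ be an abelian variety preserving~$\Delta_B$. Then the action of every finite subgroup $G\subset A$ of odd order lifts to a birational action of $G$ on~$X$.
\end{lemma}

\begin{proof}
The class $\alpha$ comes from $H^2(B\setminus\Delta_B,\ZZ/2\ZZ)$, where the connected group $A$ acts trivially. So $\alpha$ is $G$-invariant. Its corestriction to $\CC(B)^G$ is the class of a conic by de Jong's theorem. The pull-back of this conic to $\CC(B)$ carries an action of $G$ and has class $|G|\alpha=\alpha$. Hence it is isomorphic to the generic fiber of~$X$.
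\end{proof}

\begin{remark}
For topological manifolds with arbitrarily large finite symmetry groups and no circle actions, see~\cite{Mundet}. Our example was suggested by this phenomenon.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{theorem:all}]
In cases (i) and (ii) unboundedness is obvious, and in case (iii) it follows from Lemma~\ref{lemma:lift}. Conversely, suppose that $\Bir(X)$ has unbounded finite subgroups and that (i) does not hold. Let $Z$ be the base of the maximal rationally connected fibration. By Theorem~\ref{theorem:main} it is not a point.

Let $Z$ be a curve. The generic fiber is birational to a Mori surface $S$ with $K_S^2\le4$, and the kernel of $\Bir(X)\to\Aut(Z)$ has bounded finite subgroups by \cite[Theorem~1.6]{PS-3folds}. So $Z$ is an elliptic curve, and $\Sigma(S)$ is invariant under infinitely many translations. Hence $\Sigma(S)$ is empty, and Lemma~\ref{lemma:homogeneous} gives (ii) or~(iii).

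Let $Z$ be a surface, which we choose to be minimal. The kernel of $\Bir(X)\to\Aut(Z)$ has bounded finite subgroups by \cite[Corollary~4.11]{BZ}, and so does $\Aut(Z)/\Aut^0(Z)$ by \cite[Lemma~2.5]{MZ}. Thus the stabilizer of $\Delta_Z$ in the abelian variety $\Aut^0(Z)$ is infinite, which gives~(iii).

If $\dim Z=3$, then $\Bir(X)$ is Jordan and its finite abelian subgroups have bounded rank. So it has elements of arbitrarily large finite order, and (ii) holds by \cite[Theorem~2.9]{Xu}; see also~\cite{Golota}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:example}]
Let $A$ be an abelian surface whose N\'eron--Severi group is generated by a principal polarization~$h$; in particular, $A$ is simple. Put $k=\CC(A)$. Choose a basis of $H^1(A,\ZZ)$ such that $h=e_1\wedge e_2+e_3\wedge e_4$. We have
$$
\Br(A)=H^2(A,\QQ/\ZZ)/(h\otimes\QQ/\ZZ)\subset\Br(k).
$$
Let $\alpha$ be the image of
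$$
b=e_1\wedge e_2+e_1\wedge e_3+e_2\wedge e_4\in H^2(A,\ZZ/2\ZZ).
$$
Then $\alpha\ne0$, and its only preimages in $H^2(A,\ZZ/2\ZZ)$ are $b$ and $b+h$. Both have non-zero Pfaffian, so they are non-degenerate forms on $H_1(A,\ZZ/2\ZZ)$. By de Jong's theorem there is a conic bundle $X\to A$ with class~$\alpha$.

For odd $n$ the group $A[n]$ acts birationally on $X$ by Lemma~\ref{lemma:lift}. So $\Bir(X)$ has unbounded finite subgroups. Following \cite{Zarhin}, consider the total space $L$ of a line bundle of class~$nh$. It carries a faithful action of a Heisenberg group, a central extension of $A[n]$ by $\ZZ/n\ZZ$ whose abelian subgroups have index at least~$n^2$. This group acts birationally on $X\times_AL$, which is birational to $X\times\PP^1$. Hence $\Bir(X\times\PP^1)$ is not Jordan.

Suppose that $\Bir(X\times\PP^1)$ has a connected algebraic subgroup that is not linear. It acts regularly on a smooth projective model $W$, see \cite{Brion}. The Albanese variety of $W$ is~$A$, and the kernel of the action on $A$ is linear by the Nishi--Matsumura theorem (see \cite{BSU}). Since $A$ is simple, the group is transitive on~$A$. By Rosenlicht's decomposition (see \cite{BSU}) the same holds for the identity component $C$ of its center. Let $H$ be the kernel of $C\to A$. Then $W\cong(C\times S)/H$, where $S$ is a fiber of $W\to A$, a smooth rational surface.

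The commutative linear group $H$ splits as $H^0\times\Gamma$ with $\Gamma$ finite, and $H^0$ has no non-trivial torsors over~$k$. So the generic fiber of $W\to A$ is the twist $S'$ of $S$ by the $\Gamma$-torsor $C/H^0\to A$. In particular, $\Gamma$ is a quotient of $H_1(A,\ZZ)$. Replace $S$ by a $\Gamma$-Mori fiber space.

The surface $S'$ is birational over $k$ to the product of $\PP^1$ and a conic with class~$\alpha$. Hence the kernel of $\Br(k)\to\Br(k(S'))$ equals $\{0,\alpha\}$. By the Hochschild--Serre spectral sequence, this kernel is also the image of the composition
$$
\Pic(S)^\Gamma\stackrel{\omega}{\longrightarrow}H^2(\Gamma,\QQ/\ZZ)\longrightarrow H^2(A,\QQ/\ZZ)\longrightarrow\Br(k),
$$
where $\omega$ is the obstruction to linearization. The map $\omega$ vanishes on $K_S$ and on the classes of invariant curves. Modulo these, $\Pic(S)^\Gamma$ is generated by classes of the following kinds: the line on~$\PP^2$; the fiber of an equivariant conic bundle; the class of bidegree $(1,1)$ on $\PP^1\times\PP^1$, when $\Gamma$ interchanges the rulings. One of these generators must map to~$\alpha$.

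The first kind gives a class killed by~$3$, so it does not map to~$\alpha$. For the second kind, the obstruction is killed by $2$ and comes from the image of $\Gamma$ in $\PGL_2(\CC)$, which has at most two generators. For the third kind, the obstruction is killed by $2$ and comes from the image of $\Gamma$ in $\Aut(\PP^1\times\PP^1)$. This image has at most three generators. Indeed, its subgroup preserving the rulings commutes with an element interchanging them, and so acts faithfully on each factor. Thus $\alpha$ has a preimage in $H^2(A,\ZZ/2\ZZ)$ that factors through a quotient of $H_1(A,\ZZ/2\ZZ)$ of dimension at most~$3$. Such a form is degenerate, a contradiction.

Therefore, all connected algebraic subgroups of $\Bir(X\times\PP^1)$, and hence of $\Bir(X)$, are linear. A non-trivial one in $\Bir(X)$ would make $X$ birational to the product of a surface and~$\PP^1$. Since $A$ has no rational curves, this would force $\alpha=0$.
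\end{proof}

\end{document}
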